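\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sH}{\mathcal{H}}
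\newcommand{\sF}{\mathcal{F}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cD}{\check{D}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}

\title{Finiteness of Unlikely Newton Loci in the Moduli of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove finiteness theorems for Newton loci in the moduli space $\sfM_g$ of smooth curves, in every characteristic that is large in terms of $g$. Only finitely many supersingular curves have $a$-number at most $\sqrt g/108$. Only finitely many curves have $a$-number one and all slopes at least $6/g$. In prime genus, entire Newton strata are finite, including the stratum with slopes $5/11$ and $6/11$ singled out by Oort. No exceptional locus is removed from $\sfM_g$ in these statements. The proofs combine horizontal flags in crystalline cohomology with the Ax--Schanuel theorem for the Ceresa normal function.
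\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main Results}

The moduli space $\sfM_g$ has dimension $3g-3$, while a Newton stratum of $\sfA_g$ can have codimension as large as $\lfloor (g+1)^2/4\rfloor$. For large $g$, the deeper strata should therefore contain very few Jacobians of smooth curves. The basic case is the following.

\begin{question}[Oort; see {\cite[Question~1.5]{UY}}]
What is the dimension of the locus of supersingular curves of genus $g$?
\end{question}

Urbanik and Yang \cite[Thm.~1.6]{UY} recently showed that for $g\ge16$ the positive-dimensional components of this locus, taken over all primes, are not Zariski dense. For large $p$ they lie on the reductions of finitely many proper Shimura subvarieties of $\sfA_g$. These subvarieties are not known, and the theorem gives no information about what happens on them. Our purpose is to work on an arbitrary such subvariety, and so to prove finiteness statements on the whole of $\sfM_g$.

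Recall that the \textbf{$a$-number} of a curve $C$ is $\dim\Hom(\alpha_p,J(C))$. Abelian varieties with $a$-number one are open and dense in every non-ordinary Newton stratum of $\sfA_g$ \cite{LO,Oo01}. In the three theorems below, curves are smooth, defined over $\Fpbar$, and counted up to isomorphism.

\begin{theorem}\label{thm:ss}
For every $g\ge2$, the following hold for all sufficiently large primes $p$.
\begin{enumerate}[label=\upshape(\alph*)]
\item If $g\ge11$, only finitely many supersingular curves of genus $g$ have $a$-number one.
\item Only finitely many supersingular curves of genus $g$ have $a$-number at most $\sqrt g/108$.
\item For every $a$, the locus of supersingular curves of genus $g$ and $a$-number $a$ has dimension at most $120a$.
\end{enumerate}
\end{theorem}

\noindent In particular, the bound in (c) does not depend on $g$. When the $a$-number is one, supersingularity can be replaced by a much weaker condition.

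\begin{theorem}\label{thm:slopes}
For every $g\ge 2$ and all sufficiently large $p$, only finitely many curves of genus $g$ have $a$-number one and all Newton slopes at least $6/g$.
\end{theorem}

In \cite[\S8.5]{Oo05}, Oort suggested that Newton polygons of large codimension whose slopes have large denominators should not occur for Jacobians. His example was the polygon with slopes $5/11$ and $6/11$ in genus $11$. For such polygons in prime genus we need no hypothesis on the $a$-number.

\begin{theorem}\label{thm:prime}
Let $g$ be prime, and suppose that $6\le d<g/2$ or that $(g,d)=(11,5)$. For all sufficiently large $p$, only finitely many curves of genus $g$ have the Newton polygon with slopes $d/g$ and $(g-d)/g$.
\end{theorem}

A condition on the slopes alone cannot give finiteness in general.

\begin{example}
Let $\ell\ge5$ be prime and let $p$ be a primitive root modulo $\ell$. The curves $y^\ell=x(x-1)(x-t)$ form a non-isotrivial family of genus $g=\ell-1$. Frobenius cyclically permutes the $g$ eigenspaces of $\mu_\ell$ in crystalline cohomology. It is divisible by $p$ on the $\lfloor \ell/3\rfloor$ eigenspaces that are purely of Hodge type $(1,0)$. Hence all slopes of all members are at least $1/4$. So the hypothesis on the $a$-number cannot be dropped from Theorem~\ref{thm:slopes}.
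\end{example}

\begin{remark}
We do not answer Oort's question in full. We do not exclude positive-dimensional supersingular families with $a$-number larger than $\sqrt g/108$. We also give no bound for the excluded primes, and we say nothing about the existence of isolated points. The constants $108$ and $120$ have not been optimized.
\end{remark}

\subsection{Unlikely Newton Loci --- Earlier Work}

We refer to \cite{Pr} for a survey, and mention the results closest to ours.
\begin{itemize}
\item[(i)] When $p$ is small compared with $g$, there are positive-dimensional families of smooth supersingular Artin--Schreier curves of arbitrarily large genus \cite{GV}. Clutching gives supersingular families of compact type in every characteristic. We avoid both constructions by taking $p$ large and the curves smooth.
\item[(ii)] The idea of applying a complex Ax--Schanuel theorem to a linear-algebraic condition that arises modulo $p$ is due to Urbanik and Yang \cite{UY}. They extract the condition from abelian subvarieties of a supersingular abelian variety, and they use it on Hodge-generic subvarieties of $\sfA_g$. They also treat orthogonal Shimura varieties.
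\item[(iii)] Over $\IC$, a recent preprint of Chen \cite{Ch} treats the Coleman--Oort conjecture for $g\ge1000$. That conjecture concerns Shimura varieties contained in the Torelli locus. Here one must control Shimura varieties that meet the Torelli locus in about half of their dimension, or in less. We do not use \cite{Ch}.
\end{itemize}

\subsection{Proof Strategy}

Suppose that a Newton locus has dimension at least $e\ge1$ for infinitely many $p$. Taking a Zariski closure over $\IZ$ produces a complex family of curves with some unknown Mumford--Tate group $G$. Write $D_i$ for the dimensions of the symmetric domains attached to the $\IQ$-simple factors of its monodromy group. The proof has three steps.

First, we show that along the Newton locus the Hodge filtration stays in a Schubert cell of $G$ defined by a horizontal flag. We do not identify the cell. We only compute the average of its codimension over a Frobenius orbit of Borel subgroups. This is a simple form of the use of semi-infinite orbits in \cite{GHKR}. In the supersingular case, Ax--Schanuel then gives a complex family $V$ with
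\[ \dim V\ge e+\tfrac12\sum D_i. \]

Second, we prove an upper bound $\dim V\le3\sum c_i$ for every complex family of smooth curves, where $c_i$ is a Hodge number of a single irreducible constituent. The point is that the Ceresa normal function, paired with three flat classes, is constant wherever all three are holomorphic. If $V$ is too large, Ax--Schanuel forces certain adjoint forms to lie in a small space, and the curves then map to a fixed curve. Adjoint forms and their relation to the Ceresa cycle come from Collino and Pirola \cite{CP}. Hain \cite{Ha} used the Johnson homomorphism to obstruct locally symmetric families of curves. Functional transcendence was applied to the Ceresa normal function by Gao and Zhang \cite{GZ} and by Kerr and Tayou \cite{KT}.

Third, we compare the two bounds. Usually $D_i$ is quadratic in $c_i$. The exceptions are factors of small rank, spin and exterior power representations, and unitary groups with very unequal signature. Each of these forces a contribution to the $a$-number, which turns out to be half the squared length of a cocharacter of $G$.

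\subsection{Notations and conventions}

We use cohomological conventions. Thus $\Fil^1$ is the space of holomorphic forms, and modulo $p$ it is the kernel of Frobenius $F$. The $a$-number is $\dim(\ker F\cap\operatorname{im}F)$ on $H^1_{\mathrm{dR}}$. Slopes are counted with multiplicity. We write $W(k)$ for the Witt vectors of $k$ and $\sigma$ for their Frobenius.

\section{Monodromy and Period Maps}

\subsection{Simple Factors}

\begin{setup}\label{setup}
By a \emph{family} we mean a smooth projective family of curves of genus $g\ge2$ over a smooth irreducible quasi-projective complex variety $V$, whose classifying map is quasi-finite. We freely replace $V$ by an irreducible variety \'etale over it.

Fix a Hodge-generic point $x\in V$. Put $H=H^1(C_x,\IQ)$, and let $G$ be its Mumford--Tate group. Let $G_i$, $i\in I$, be the $\IQ$-simple factors of $G^{\mathrm{der}}$, with Lie algebras $\fg_i$. By \cite[Thm.~1]{An}, the connected algebraic monodromy group is the product of the $G_i$ over a subset $I(V)\subseteq I$. If $\dim V>0$, then $I(V)\ne\emptyset$ by Torelli's theorem.

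Over $\IC$, each $G_i$ is an almost direct product of Galois-conjugate simple groups $G_\tau$. Let $\fp_\tau\subseteq\Hom(H^{1,0},H^{0,1})$ be the $(-1,1)$ part of $\operatorname{Lie}G_\tau$, and put $D_\tau=\dim\fp_\tau$. We call $\tau$ \emph{non-compact} if $D_\tau>0$. Define $\fp_i$ and $D_i$ in the same way. The minimality of $G$ gives $D_i>0$.

The $G(\IC)$-orbit of $H^{1,0}$ is a product $\cD=\prod_i\cD_i$ of flag varieties. Taking graphs identifies $\fp_i$ with an open subset of $\cD_i$. The local period map $\varphi$ at $x$ takes values in $\fp_V:=\bigoplus_{i\in I(V)}\fp_i$. The polarization identifies elements of $\fp_V$ with symmetric bilinear forms on $H^{1,0}$.
\end{setup}

\begin{definition}
A \emph{constituent} for $G_i$ is a non-trivial irreducible $G_\tau$-submodule $U\subseteq H_\IC$, where $G_\tau$ is a non-compact factor of $G_i$. We let $c_i$ be the largest value of $h^{0,1}(U)$ on constituents for $G_i$.
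\end{definition}

This makes sense for the following reason. On the isotypic component $U\otimes\Hom_{G_\tau}(U,H_\IC)$, the Hodge grading operator is the sum of a non-scalar operator on the first factor and an operator on the second. It has only two eigenvalues, so the second operator is scalar. Hence $U=U^{1,0}\oplus U^{0,1}$, the Hodge numbers depend only on the isomorphism class of $U$, and all other non-compact factors act trivially on $U$.

For a representation $U$ of $G_\tau$ put $\rho(U)=\frac12\sum_\chi\langle\chi,\alpha^\vee\rangle^2$. Here $\chi$ runs over the weights of $U$ and $\alpha$ is a long root. The positive integer $\rho_i:=\rho(H_\IC)$ is the same for all factors $G_\tau$ of $G_i$. By Satake's classification \cite[\S1.3]{De79}, the constituents are as follows.
\[
\begin{array}{l|l|c|c|c}
\text{real form of }G_\tau & U & h^{0,1}(U) & D_\tau & \rho(U)\\ \hline
\Sp_{2m} & \text{standard} & m & m(m+1)/2 & 1\\
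\mathrm{SO}^*_{2m},\ m\ge4 & \text{standard} & m & m(m-1)/2 & 2\\
\SU(r,s) & \text{standard or dual} & r\text{ or }s & rs & 1\\
\SU(1,m-1) & \bigwedge^j & \frac jm\dim U\text{ or }\frac{m-j}m\dim U & m-1 & \frac{j(m-j)}{m(m-1)}\dim U\\
\mathrm{Spin}(2,b),\ b\ge5 & \text{(half-)spin} & \frac12\dim U & b & \frac14\dim U
\end{array}
\]
We call $U$ \emph{balanced} if $\frac14\le h^{0,1}(U)/\dim U\le\frac34$.

\begin{lemma}\label{lem:table}
Every constituent satisfies $\dim U\le2\rho(U)D_\tau$. If $U$ is balanced, then
\[3h^{0,1}(U)\le \tfrac14D_\tau+27\rho(U).\]
\end{lemma}

\begin{proof}
The first claim is read off from the table. Let $U$ be balanced and put $c=h^{0,1}(U)$. In the first three rows $c^2\le3D_\tau$, and we use $3c\le c^2/12+27$. In the last two rows $c\le4\rho(U)$.
\end{proof}

\subsection{Ax--Schanuel}

We use the following form of the Ax--Schanuel theorem \cite[Thm.~1.1]{BT}; see also \cite[Thm.~A]{BCFN}.

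\begin{theorem}\label{thm:AS}
Consider an admissible graded-polarizable integral variation of mixed Hodge structures on $V$, with connected algebraic monodromy group $\IG$. Let $P\to V$ be the algebraic $\IG$-torsor obtained as the Zariski closure of a horizontal leaf in the frame bundle. Let $Y$ be an irreducible analytic germ in this leaf whose image in $V$ is Zariski dense. Then the Zariski closure of $Y$ in $P$ has dimension at least $\dim Y+\dim\IG$.
\end{theorem}

We regard a point of $P$ above $y$ as an isomorphism from the fibre at $y$ to the fibre at $x$. For the variation $H$, transporting $\Fil^1_y$ gives a $\IG$-equivariant map $P\to\cD_V:=\prod_{i\in I(V)}\cD_i$. It restricts to $\varphi$ on the leaf. Since $\IG$ acts transitively on $\cD_V$, the preimage $P_Z$ of a closed subvariety $Z\subseteq\cD_V$ satisfies
\begin{equation}\label{eq:PZ}
\dim P_Z=\dim V+\dim\IG-\codim Z.
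\end{equation}

\begin{corollary}\label{cor:AS}
Let $Z_i\subseteq\cD_i$ be irreducible closed subvarieties. Let $Y\subseteq V$ be an irreducible analytic germ at $x$ with $\varphi(Y)\subseteq\prod_iZ_i$, and let $V'$ be the smooth locus of its Zariski closure. Then the family over $V'$ has generic Mumford--Tate group $G$, we have $I(V')\subseteq I(V)$, and
\[\dim V'\ge\dim Y+\sum_{i\in I(V')}\codim Z_i.\]
\end{corollary}

\begin{proof}
The non-generic points of $V$ form a countable union of closed subvarieties. None of these contains $V'$, since none contains $x$. This gives the first two claims. Let $Z=\prod_{i\in I(V')}Z_i$. In the torsor attached to $V'$, the horizontal lift of an open piece of $Y$ lies in $P_Z$. Now apply Theorem~\ref{thm:AS} and \eqref{eq:PZ}.
\end{proof}

\section{Dimension Bounds (complex case)}

In this section we prove the following.

\begin{theorem}\label{thm:bound}
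Let $V$ be a family as in Setup~\ref{setup}.
\begin{enumerate}[label=\upshape(\alph*)]
\item We have $\dim V\le3\sum_{i\in I(V)}c_i$.
\item Suppose that $G^{\mathrm{der}}$ is $\IQ$-simple, that every $G_\tau$ has real form $\SU(r,s)$ with $r>s\ge1$, and that $H_\IC=\bigoplus_\tau(U_\tau\oplus U_\tau^\vee)$ with $U_\tau$ standard. Then $\dim V\le2s+r$. If there is only one $\tau$, then $\dim V\le2s+\max(s,r-2)$.
\end{enumerate}
\end{theorem}

We may assume that the family has a section and that its algebraic monodromy group is connected.

\subsection{Adjoint Forms}

Let $X\to\Delta$ be the restriction of the family to a holomorphic disc with coordinate $t$. Suppose that a flat class $\alpha$ lies in $\Fil^1$ over all of $\Delta$. Integrating $\alpha$ along the fibres, starting from the section, gives a multivalued holomorphic function with constant periods. Its differential $\tilde\alpha$ is a closed holomorphic $1$-form on $X$ which restricts to $\alpha$ on each fibre.

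For two such classes, define the \emph{adjoint form} $w(\alpha,\beta)\in H^0(C_t,\Omega^1)$ by
\[\tilde\alpha\wedge\tilde\beta=w(\alpha,\beta)\wedge dt.\]
The linear relation between three vectors in a plane gives an identity of quadratic differentials
\begin{equation}\label{eq:pluecker}
w(\alpha,\beta)\gamma+w(\beta,\gamma)\alpha+w(\gamma,\alpha)\beta=0.
\end{equation}

\begin{lemma}\label{lem:fixed}
Let $W$ be a space of flat classes lying in $\Fil^1$ over $\Delta$. Suppose that $w(W,W)\subseteq W$ for every $t$. Let $\alpha,\beta\in W$ be linearly independent, and define meromorphic functions $z,h$ on $X$ by the fibrewise equations $\beta=z\alpha$ and $\alpha=h\,dz$. Then $\partial h/\partial t=0$ in the local coordinates $(z,t)$.
\end{lemma}

\begin{proof}
Write $\tilde\alpha=h\,dz+f_0\,dt$ and $\tilde\beta=zh\,dz+f_1\,dt$. Then $w(\alpha,\beta)/\alpha=f_1-zf_0$. The forms are closed, so $\partial_zf_0=\partial_th$ and $\partial_zf_1=z\,\partial_th$. Therefore
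\begin{equation}\label{eq:ht}
\partial_th=-\partial_z^2\bigl(w(\alpha,\beta)/\alpha\bigr).
\end{equation}
Put $m=\dim W$, and let $C'_t\subseteq\IP(W^\vee)$ be the image of $C_t$ under the linear system $W$. This is a non-degenerate curve in $\IP^{m-1}$. Either it has degree at least $m$, which is an open condition on $t$, or it is a rational normal curve.

Suppose first that $\deg C'_t\ge m$ on a non-empty open set, and fix $t$ in that set. Let $\alpha_0\in W$ be general and put $A=w(\alpha_0,\cdot)\in\End(W)$. Then $A\alpha_0=0$. If $Q\in W^\vee$ represents a point of $C'_t$ with $Q(\alpha_0)=0$, then \eqref{eq:pluecker} gives
\[Q(A\beta')\,Q(\gamma')=Q(A\gamma')\,Q(\beta')\qquad(\beta',\gamma'\in W).\]
So $Q$ is an eigenvector of the transpose of $A$ on the $(m-1)$-dimensional space $(W/\IC\alpha_0)^\vee$. By the general position theorem \cite[Ch.~III, \S1]{ACGH}, there are at least $m$ such points and any $m-1$ of them are linearly independent. Hence $A$ is scalar on $W/\IC\alpha_0$.

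Thus $\alpha_0\wedge\beta'\wedge w(\alpha_0,\beta')=0$ in $\bigwedge^3W$ for general $\alpha_0$ and all $\beta'$, and so for all $\alpha_0$. In particular $w(\alpha,\beta)/\alpha$ is a polynomial of degree at most one in $z$. By \eqref{eq:ht}, $\partial_th$ vanishes on an open set, and hence everywhere.

Suppose now that every $C'_t$ is a rational normal curve. After shrinking $\Delta$, the maps $C_t\to C'_t\simeq\IP^1$ vary holomorphically. The functions $z$ and $w(\alpha,\beta)/\alpha$ are pulled back from $C'_t$, so by \eqref{eq:ht} the same is true of $\partial_th$. The trace of $\alpha$ to $C'_t$ is a holomorphic form on $\IP^1$, so the trace of $h$ is zero for all $t$. Differentiating at fixed $z$ shows that the trace of $\partial_th$ is zero. A function that is pulled back from $C'_t$ and has trace zero vanishes.
\end{proof}

\subsection{The Ceresa Normal Function}

Use the section to embed each curve $C_y$ in its Jacobian. The Ceresa cycle $C_y-[-1]_*C_y$ bounds a $3$-chain $\Gamma_y$. It defines an admissible variation of mixed Hodge structures \cite{Sa}
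\[0\to\IL\to\IE\to\IQ(0)\to0,\qquad \IL=\textstyle\bigl(\bigwedge^3H^\vee\bigr)(-1).\]
For $\omega\in\Fil^2\bigwedge^3H_{\IC}$ at $y$, viewed as a translation-invariant form on $J(C_y)$, put $\nu_y(\omega)=\int_{\Gamma_y}\omega$. Up to sign,
\begin{equation}\label{eq:nu}
\nu_y(\omega)=\langle e_F-e_\IZ,\omega\rangle .
\end{equation}
Here $e_\IZ$ is a flat rational lift of $1$, and $e_F$ is any lift of $1$ to $\Fil^0\IE_y$. The choice of $e_F$ does not matter, because $\Fil^0\IL$ annihilates $\Fil^2\bigwedge^3H_\IC$.

\begin{lemma}\label{lem:derivative}
Let $\alpha,\beta,\gamma$ be flat classes over a disc $\Delta$, with $\alpha,\beta$ in $\Fil^1$. Then
\[d\,\nu_t(\alpha\wedge\beta\wedge\gamma)=\pm2\Bigl(\int_{C_t}w(\alpha,\beta)\wedge\gamma\Bigr)dt.\]
In particular, $\nu_t(\alpha\wedge\beta\wedge\gamma)$ is constant if $\gamma$ also lies in $\Fil^1$ over $\Delta$.
\end{lemma}

\begin{proof}
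Trivialize the Jacobians over $\Delta$ as a family of real tori. A flat class gives a constant $1$-form on the torus. For $\alpha$ and $\beta$, the pullbacks of these forms to $X$ are $\tilde\alpha$ and $\tilde\beta$. Write $\tilde\gamma$ for the third pullback.

Along a path in $\Delta$, the chain $\Gamma_t$ changes by the chain swept out by the Ceresa cycle. Since $[-1]$ acts by $-1$ on constant $3$-forms, $\nu_t(\alpha\wedge\beta\wedge\gamma)$ changes by $\pm2\int\tilde\alpha\wedge\tilde\beta\wedge\tilde\gamma$. This integral is over the part of $X$ above the path. Integration along the fibres gives the formula.
\end{proof}

Let $\IG$ be the algebraic monodromy group of $H\oplus\IE$. The kernel of its action on $H$ is a vector subgroup $\fu\subseteq\IL_x$, stable under monodromy. By \cite[Thm.~1]{An}, it is normal in the generic Mumford--Tate group of $H\oplus\IE$, so it defines a subvariation of $\IL$. Its annihilator $\fu^\perp\subseteq\bigwedge^3H_\IC$ is stable under $\fp_V$.

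\begin{lemma}\label{lem:constant}
If a flat class $\omega\in\fu^\perp$ lies in $\Fil^2$ over a disc, then $\nu_t(\omega)$ is constant on that disc.
\end{lemma}

\begin{proof}
The algebraic monodromy group of $\IE/\fu$ is reductive, so its invariants surject onto $\IQ(0)$. By the theorem of the fixed part \cite{SZ}, the invariants form a constant subvariation. Hence $1$ has a flat lift to $\Fil^0(\IE/\fu)$. Use this lift in \eqref{eq:nu}.
\end{proof}

\begin{definition}
For a subspace $W\subseteq H^{1,0}$, put $\fn(W)=\{\theta\in\fp_V:\theta W=0\}$. The germ $\varphi^{-1}(\fn(W))$ at $x$ is the locus where the flat transport of $W$ lies in $\Fil^1$. We call $W$ \emph{persistent} if some irreducible component of this germ is Zariski dense in $V$.
\end{definition}

Every component of this germ has dimension at least $\dim V-\codim_{\fp_V}\fn(W)$. A subspace of a persistent space is persistent.

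\begin{proposition}\label{prop:triple}
If $\alpha,\beta,\gamma\in H^{1,0}$ span a persistent space, then $\alpha\wedge\beta\wedge\gamma\in\fu^\perp$.
\end{proposition}

\begin{proof}
Put $\omega=\alpha\wedge\beta\wedge\gamma$. Let $Z\subseteq\cD_V$ be the closure of $\fn(\langle\alpha,\beta,\gamma\rangle)$, and let $Y$ be a Zariski dense component of the germ $\varphi^{-1}(Z)$. Let $P$ be the $\IG$-torsor attached to $H\oplus\IE$. Formula \eqref{eq:PZ} holds for this torsor too, and $P_Z$ is stable under $\fu$.

If $b\in P_Z$ lies above $y$, then $\alpha,\beta,\gamma\in b(\Fil^1_y)$. So
\[f(b)=\langle b(e_F)-e_\IZ,\omega\rangle\]
does not depend on the choice of $e_F\in\Fil^0\IE_y$, and it defines a regular function on $P_Z$. An element $v\in\fu_\IC$ changes $f$ by $\langle v,\omega\rangle$. If $\omega\notin\fu^\perp$, every fibre of $f$ therefore has dimension at most
\[\dim P_Z-1<\dim Y+\dim\IG.\]
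By \eqref{eq:nu} and Lemma~\ref{lem:derivative}, $f$ is constant on the horizontal lift of $Y$. This contradicts Theorem~\ref{thm:AS}.
\end{proof}

\begin{proposition}\label{prop:closed}
Let $\alpha,\beta\in H^{1,0}$ span a persistent plane. Put $\fn=\fn(\langle\alpha,\beta\rangle)$ and $W=\bigcap_{\theta\in\fn}\ker\theta\subseteq H^{1,0}$. If $W\wedge W\wedge H^{1,0}\subseteq\fu^\perp$, then $\fp_V\alpha=0$.
\end{proposition}

\begin{proof}
Let $W^\perp\subseteq H_\IC$ be the symplectic orthogonal of $W$. The elements of $\fn$ are symmetric, so $W^\perp=H^{1,0}+\fn H^{1,0}$. For $\alpha',\beta'\in W$, $\gamma\in H^{1,0}$ and $\theta\in\fn$, we have
\[\alpha'\wedge\beta'\wedge\theta\gamma=\theta(\alpha'\wedge\beta'\wedge\gamma)\in\fu^\perp.\]
Thus $W\wedge W\wedge W^\perp\subseteq\fu^\perp$. This relation is preserved by flat transport.

Let $Y$ be a Zariski dense component of $\varphi^{-1}(\fn)$. The space $W$ stays in $\Fil^1$ along $Y$. On every disc in $Y$, Lemmas~\ref{lem:derivative} and~\ref{lem:constant} show that $w(W,W)$ is orthogonal to $W^\perp$. Hence $w(W,W)\subseteq W$.

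By Lemma~\ref{lem:fixed}, the image of $(z,h):C_y\to\IP^1\times\IP^1$ is independent of $y$ on a connected open subset $Y^\circ$ of the smooth locus of $Y$. Let $C_0$ be the normalization of this image. We obtain a holomorphic family of maps $C_y\to C_0$ of degree at most $2g-2$. Under these maps $\alpha$ is the pullback of the fixed form $h\,dz$, which is holomorphic because its pullback is.

These maps lift $Y^\circ$ to the scheme of morphisms $C_y\to C_0$ of bounded degree, which is of finite type over $V$. The Zariski closure of the lift dominates $V$, and on it the pullback of the class of $h\,dz$ is a global flat section. So $\alpha$ is fixed by a subgroup of finite index in $\pi_1(V)$. It is therefore killed by $\fp_V$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bound}}

\begin{proof}[Proof of (a)]
Let $V$ be a counterexample of minimal dimension. Then $\dim V>0$, so $\fp_V\ne0$. Call a vector in $H^{1,0}$ \emph{elementary} if it is killed by $\fp_V$ or lies in a constituent for some $G_i$ with $i\in I(V)$. Elementary vectors span $H^{1,0}$.

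We claim that any three elementary vectors span a persistent space $W_0$. Each of them is moved by at most one $\fp_i$, and its annihilator in that $\fp_i$ has codimension at most $c_i$. So $\fn(W_0)=\bigoplus_{i\in I(V)}\fn_i$, where $\fn_i\subseteq\fp_i$ has codimension $b_i\le3c_i$. Let $Y$ be a component of $\varphi^{-1}(\fn(W_0))$, and let $V'$ be the smooth locus of its Zariski closure. Corollary~\ref{cor:AS} gives
\[\dim V'\ge\dim V-\sum_{i\in I(V)}b_i+\sum_{i\in I(V')}b_i\ge\dim V-3\sum_{i\in I(V)\smallsetminus I(V')}c_i>3\sum_{i\in I(V')}c_i.\]
By minimality $\dim V'=\dim V$, which proves the claim.

Proposition~\ref{prop:triple} now gives $\bigwedge^3H^{1,0}\subseteq\fu^\perp$. Choose independent elementary vectors $\alpha,\beta$ with $\fp_V\alpha\ne0$. They contradict Proposition~\ref{prop:closed}.
\end{proof}

\begin{proof}[Proof of (b)]
We may assume $\dim V>0$. Write $H^{1,0}=\bigoplus_\tau(A_\tau\oplus B_\tau)$, where $\dim A_\tau=r$, $\dim B_\tau=s$ and $\fp_\tau=A_\tau^\vee\otimes B_\tau^\vee$. Choose independent $\alpha,\beta$ in one $A_\tau$, and define $\fn$ and $W$ as in Proposition~\ref{prop:closed}. Then $\fn(W)=\fn$ has codimension $2s$.

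If $\gamma$ lies in some $A_{\tau'}$ or $B_{\tau'}$, then $\fn(W+\IC\gamma)$ has codimension at most $2s+r$. If $\tau'=\tau$, it has codimension at most $2s+\max(s,r-2)$.

Suppose that $\dim V$ exceeds the stated bound. Then every component $Y$ of $\varphi^{-1}(\fn(W+\IC\gamma))$ has positive dimension. Since $I$ has one element, the resulting $V'$ has $I(V')=I$. Corollary~\ref{cor:AS} then gives $\dim V'=\dim V$. So $W+\IC\gamma$ is persistent for every such $\gamma$, and Proposition~\ref{prop:triple} gives $W\wedge W\wedge H^{1,0}\subseteq\fu^\perp$. As $\fp_V\alpha\neq0$, this contradicts Proposition~\ref{prop:closed}.
\end{proof}

\section{From Large Characteristic to Characteristic Zero}

\subsection{Dieudonn\'e Modules with $G$-structure}

Let $G\subseteq\GL(H)$ be as in Setup~\ref{setup}. Choose a Galois number field $L\subset\IC$ that splits $G$. Choose $N$ so that $\sO_L[1/N]$ is \'etale over $\IZ[1/N]$, and so that $G$ extends to a reductive subgroup of $\GL(H_{\IZ[1/N]})$ which splits over $\sO_L[1/N]$. We also require two decompositions to extend over $\sO_L[1/N]$: that of $\operatorname{Lie}G_L$ into its centre and simple ideals, and that of $H_L$ into isotypic components. Let $\mu$ be a cocharacter of $G$ over $\sO_L[1/N]$ that is conjugate to the Hodge cocharacter, which has weight $1$ on $H^{1,0}$ and weight $0$ on $H^{0,1}$.

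\begin{definition}
Let $k$ be an algebraically closed field of characteristic $p\nmid N$, and fix $\sO_L\to W(k)$. A \emph{$G$-Dieudonn\'e module} is $M=H_{\IZ[1/N]}\otimes W(k)$ with a Frobenius of the form
\[F=\psi\circ\mu(p),\qquad\psi\in G(W(k))\,\sigma.\]
Conjugation by $F$ preserves each $\fg_i\otimes W(k)[1/p]$. We write $\delta_i$ for the sum of its positive slopes there.
\end{definition}

The aim of this section is the following statement.

\begin{proposition}\label{prop:transfer}
Fix $g$, a Newton polygon $\xi$, and integers $a$ and $e\ge1$. Suppose that for infinitely many $p$, the locus in $\sfM_{g,\Fpbar}$ with Newton polygon $\xi$ and $a$-number $a$ has dimension at least $e$. Then there are a complex family $V$, with generic Mumford--Tate group $G$, and a $G$-Dieudonn\'e module with Newton polygon $\xi$ and $a$-number $a$, such that
\begin{equation}\label{eq:lower}
\dim V\ge e+\sum_{i\in I(V)}\frac{D_i-\delta_i}2.
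\end{equation}
\end{proposition}

The term $(D_i-\delta_i)/2$ comes from the next lemma. Slope filtrations are taken with the smaller slopes as subobjects. A Borel subgroup of $G$ over $W(k)[1/p]$ extends uniquely over $W(k)$, so it has a reduction.

\begin{lemma}\label{lem:borel}
Let $M$ be a $G$-Dieudonn\'e module. Let $B$ be a Borel subgroup of $G$ over $W(k)[1/p]$ that preserves the slope filtration. Put $B_j=F^jBF^{-j}$, and suppose that $B_m=B$ for some $m\ge1$. Then for each $i$ there is a $j$ such that the orbit of the Hodge filtration in $\cD_{i,k}$, under the reduction of $B_j$, has codimension at least $(D_i-\delta_i)/2$.
\end{lemma}

\begin{proof}
Let $\fr_j\subset\fg_i\otimes W(k)[1/p]$ be the $i$-th component of the nilradical of $\operatorname{Lie}B_j$. Put $\mathcal L_j=\det(\fr_j\cap\End M)$.

The reduction of $B_j$ and the stabilizer of $\Fil^1\subset M/pM$ contain a common maximal torus. Lifting it, we find a cocharacter $\mu_j$ of $B_j$ over $W(k)$ with weights $0,1$ on $M$, whose weight $1$ space reduces to $\Fil^1$. Let $n_j^\pm$ be the dimension of the weight $\pm1$ part of $\fr_j$. Then $n_j^++n_j^-=D_i$. The orbit in question, and the image of the differential of its orbit map, both have dimension $n_j^-$. So its codimension is $n_j^+$.

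The lattice $F^{-1}(pM)$ is the preimage of $\Fil^1$ in $M$, so $F^{-1}M=\mu_j(p)^{-1}M$. Hence
\[F^{-1}\mathcal L_{j+1}=\det\bigl(\fr_j\cap\End(F^{-1}M)\bigr)=p^{-(n_j^+-n_j^-)}\mathcal L_j.\]
Therefore the average of $n_j^+-n_j^-$ over $0\le j<m$ is the sum of the slopes of $\fr_0$. The space $\fr_0$ contains the whole negative slope part of $\fg_i$ and has no positive slopes. Since $\fg_i$ is self-dual, the sum is $-\delta_i$. So the average of $n_j^+$ is $(D_i-\delta_i)/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transfer}}

\paragraph{Step 1: spreading out.} Work in the fine moduli scheme of curves with level $3$ structure over $\IZ[1/3]$. For infinitely many $p$, choose an irreducible $e$-dimensional subvariety $S_p$ over $\Fpbar$ in the given locus. Let $\sV$ be a reduced closed subscheme that is minimal among those containing infinitely many $S_p$, and discard the other $S_p$. Then $\sV$ is integral and dominates $\Spec\IZ$. Moreover,
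\begin{equation}\label{eq:generic}
\text{each proper closed subset of $\sV$ contains only finitely many $S_p$.}
\end{equation}
Property \eqref{eq:generic} persists if we replace $\sV$ by an integral scheme \'etale over it, replace each $S_p$ by a component of its preimage, and discard finitely many $p$.

We may thus assume that $\sV$ is smooth and affine over $\sO_L[1/N]$, with irreducible complex fibre $V_0$ whose monodromy lies in its generic Mumford--Tate group $G$. The group $G$ is the stabilizer of finitely many tensors of weight zero. They are absolute Hodge \cite{De82}. So, after enlarging $L$ and $N$, they define horizontal tensors on the de Rham bundle $\sH$ over $\sV$. We may also assume that the frames respecting these tensors form a $G$-torsor, and that in such frames $\Fil^1$ is \'etale locally $G$-conjugate to the weight $1$ space of $\mu$.

By the theorem of Blasius and Wintenberger, the tensors are fixed by the crystalline Frobenius at closed points (\cite{Bl}; see \cite[(1.5.4)]{Ki}). Since they are horizontal, they are Frobenius-invariant on each fibre $\sV_{\Fpbar}$. The crystalline cohomology at any algebraically closed point of positive characteristic is therefore a $G$-Dieudonn\'e module. We take the one at a geometric generic point of $S_p$. After passing to a subsequence, the numbers $\delta_i$ do not depend on $p$.

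\paragraph{Step 2: a horizontal flag.} Fix $p$. Let $\kappa$ be a separable closure of the function field of $S_p$, and let $\Lambda$ be a Cohen ring of $\kappa$ with a Frobenius lift. Lift $\Spec\kappa\to\sV$ to $\Lambda$. This gives a free $\Lambda$-module $\sH_\Lambda$ with a connection, a Frobenius, and invariant horizontal tensors. Their stabilizer is isomorphic to the split group $G_\Lambda$.

The slope filtration of $\sH_\Lambda[1/p]$ is horizontal. Since $\kappa$ is separably closed, its graded piece of slope $\lambda$ has a basis of horizontal vectors with $F^mv=p^{m\lambda}v$, for $m$ sufficiently divisible (\cite[\S2.6]{Ka79}, \cite[\S\S3--4]{Ke}). These vectors define a $\IQ_{p^m}$-structure on the graded module.

The slope filtration is exact and compatible with tensor products. Its stabilizer in $G$ is therefore a parabolic subgroup $Q$, and the Levi quotient $J$ of $Q$ is the group of graded automorphisms fixing the tensors. The tensors are rational for the above structure, so $J$ descends to $\IQ_{p^m}$. Over the maximal unramified extension $\IQ_p^{\mathrm{ur}}$, the group $J$ is quasi-split by Steinberg's theorem. It is in fact split there, because it splits over $\Lambda[1/p]$ and $\IQ_p^{\mathrm{ur}}$ is algebraically closed in $\Lambda[1/p]$.

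After enlarging $m$, we may thus assume that $J$ splits over $\IQ_{p^m}$. Choose a Borel subgroup of $J$ over this field, and let $B\subset Q$ be its preimage. Lemma~\ref{lem:borel} applies to $B$ after the Frobenius-equivariant base change $\Lambda\to W(\bar\kappa)$. For each $i$, replace the $i$-th component of $B$ by that of the $B_j$ given by the lemma.

The new $B$ again comes from a Borel subgroup of $J$ over $\IQ_{p^m}$. So it stabilizes a $\IQ_{p^m}$-rational full flag in each graded piece, and hence a horizontal full flag in $\sH_\Lambda[1/p]$. Intersect this flag with $\sH_\Lambda$ and reduce modulo $p$.

Now replace $S_p$ by a smooth variety \'etale over it. We obtain a horizontal full flag $\sF_\bullet$ of $\sH|_{S_p}$ with the following properties:
\begin{itemize}
\item[-] each $\Fil^1+\sF_j$ is a subbundle;
\item[-] at each point, $\sF_\bullet$ is stable under a Borel subgroup of $G$, and the orbit of $\Fil^1$ in $\cD_i$ under this subgroup has codimension at least $(D_i-\delta_i)/2$ for every $i$.
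\end{itemize}

\paragraph{Step 3: passing to the limit.} The scheme $\sV$ has countably many closed subsets. By \eqref{eq:generic}, we can choose $x_p\in S_p(\Fpbar)$ so that each proper closed subset contains only finitely many $x_p$. Completing $S_p$ at $x_p$ gives a map $\Spec\Fpbar[[t_1,\dots,t_e]]\to\sV$ that is injective on tangent spaces.

A non-principal ultraproduct of the fields $\Fpbar$ is isomorphic to $\IC$ as an $L$-algebra. Taking ultraproducts coefficient by coefficient, we get a map
\[\iota:\Spec\IC[[t_1,\dots,t_e]]\to V_0\]
that is injective on tangent spaces. Its centre $x$ lies on no proper subvariety defined over $\overline\IQ$, so it is Hodge-generic by \cite{De82}. In the same way we get a horizontal full flag $\sF_\bullet$ of $\iota^*\sH$ such that each $\Fil^1+\sF_j$ is a subbundle. At $x$ this flag is stable under a Borel subgroup $B\subset G_\IC$, and the orbit $B\cdot\Fil^1_x$ has closure $\prod_iZ_i$ with $\codim Z_i\ge(D_i-\delta_i)/2$.

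In flat coordinates $\sF_\bullet$ is constant. So $\varphi\circ\iota$ lands in the set $\Omega$ of subspaces in $\cD$ that have the same position as $\Fil^1_x$ relative to $\sF_\bullet$. We claim that $\Omega=B\cdot\Fil^1_x$. Choose a maximal torus $T\subset B$. Every $B$-orbit in $\cD$ contains a $T$-fixed point. Such a point is the weight $1$ space of a cocharacter of $T$, so it is a sum of full weight spaces and is determined by its character. That character is the sum of the characters of those lines $\sF_j/\sF_{j-1}$ at which the induced filtration on the subspace jumps. Hence $\Omega$ contains only one $T$-fixed point, and the claim follows.

The analytic germ $\varphi^{-1}(\prod_iZ_i)$ at $x$ thus contains a smooth formal germ of dimension $e$. It therefore has an irreducible component $Y$ of dimension at least $e$. Corollary~\ref{cor:AS}, applied to $Y$, gives a family $V$ satisfying \eqref{eq:lower}. \qed

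\section{Intersections with Newton Loci}

\subsection{The $a$-number and Cocharacters}

Let $M$ be a $G$-Dieudonn\'e module with $a$-number $a$. Frobenius permutes the $G$-isotypic components $H_\pi$ of $M$, sending $H_\pi$ to a Galois-conjugate component $H_{\sigma\pi}$. We call an orbit of this permutation a \emph{cycle}. Each cycle $\mathfrak c$ spans a direct summand of $(M,F)$. We write $a(\mathfrak c)$ for the $a$-number of this summand, so that $a=\sum a(\mathfrak c)$. Put $h(\pi)=h^{1,0}(H_\pi)$.

\begin{lemma}\label{lem:eta}
There is a cocharacter $\eta$ of $G_\IC\cap\Sp(H_\IC)$ with the following properties.
\begin{enumerate}[label=\upshape(\alph*)]
\item Its weights on $H_\IC$ lie in $\{-1,0,1\}$. On each cycle $\mathfrak c$, both $1$ and $-1$ have multiplicity $a(\mathfrak c)$.
\item The sum of its weights on $H_{\sigma\pi}$ is $h(\sigma\pi)-h(\pi)$. In particular $a(\mathfrak c)\ge\max_{\mathfrak c}h-\min_{\mathfrak c}h$.
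\item If $M$ is supersingular, then $\eta$ projects non-trivially to every $G_i^{\mathrm{ad}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work modulo $p$. The kernel of $F$ is the weight $1$ space of $\mu$, and the image of $F$ is the weight $0$ space of $\psi\mu\psi^{-1}$. Their stabilizers $P_1,P_2$ are parabolic, so they contain a common maximal torus $T$. Conjugate the two cocharacters into $T$, inside $P_1$ and $P_2$ respectively, and call the results $\mu_1$ and $\mu_2$. They have the same similitude character. Put $\eta=\mu_1-\mu_2$. Since $G$ is split over $\sO_L[1/N]$, we may regard $\eta$ as a cocharacter of $G_\IC$ with the same weights.

The weight $1$ space of $\eta$ is $\ker F\cap\operatorname{im}F$. On $H_{\sigma\pi}$, the weight $1$ spaces of $\mu_1$ and $\mu_2$ have dimensions $h(\sigma\pi)$ and $h(\pi)$. This gives (a) and (b).

For (c), the operator $p\operatorname{Ad}F$ preserves the lattice $\fg_i\cap\End M$. Its reduction has kernel $\fg_i\cap\operatorname{Lie}P_1$, which is the part of weight $\ge0$ for $\mu_1$. Its image is the nilradical of $\fg_i\cap\operatorname{Lie}P_2$, which is the part of weight $-1$ for $\mu_2$. Suppose that $\eta$ is trivial in $G_i^{\mathrm{ad}}$. Then the image is a complement to the kernel, and it has dimension $D_i>0$. So the reduction is not nilpotent, and $\fg_i$ has slope $-1$. But $\End M$ has only slope $0$ when $M$ is supersingular.
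\end{proof}

For fixed $g$ there are only finitely many pairs $(\xi,a)$. If one of our finiteness statements fails for infinitely many $p$, then Proposition~\ref{prop:transfer} applies with $e=1$ to one of the relevant pairs. In the proofs below, $V$, $G$ and $M$ are the objects it provides. We put $D=\sum_{i\in I(V)}D_i$ and $\delta=\sum_{i\in I(V)}\delta_i$.

\subsection{Curves with $a$-number One}

\begin{lemma}\label{lem:aone}
Suppose that $M$ has $a$-number one and no slope equal to $0$ or $1$, and that $G$ is not a torus. Then there is only one cycle and $G^{\mathrm{der}}$ is $\IQ$-simple. If $f$ is the number of factors $G_\tau$, one of the following holds, with each $U_\tau$ standard.
\begin{itemize}
\item[\upshape(S)] Every $G_\tau$ has real form $\Sp_{2m}$, $H_\IC=\bigoplus U_\tau$, and $g=fm$.
\item[\upshape(U)] Every $G_\tau$ has real form $\SU(k+1,k)$ with $k\ge1$, $H_\IC=\bigoplus(U_\tau\oplus U_\tau^\vee)$, and $g=f(2k+1)$.
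\end{itemize}
\end{lemma}

\begin{proof}
No cycle is ordinary, so each has $a(\mathfrak c)\ge1$. Thus there is one cycle, and all isotypic components are Galois conjugate. The weight $1$ of $\eta$ occurs once, so the component $U$ containing it is irreducible. Hence all components are irreducible. They have dimension at least two, as $G$ is not a torus. The weight $-1$ occurs in the component $U^\dagger$ paired with $U$ by the polarization.

We use \cite[Thms.~1.1 and 1.2]{Ka90}. An irreducible semisimple Lie subalgebra of $\End(U)$ that is normalized by $\operatorname{diag}(1,0,\dots,0)$ is $\mathfrak{sl}(U)$. One that contains $\operatorname{diag}(1,0,\dots,0,-1)$ is $\mathfrak{sl}(U)$, $\mathfrak{so}(U)$ or $\mathfrak{sp}(U)$. It follows that $G^{\mathrm{der}}$ acts on $U$ through $\Sp(U)$ if $U=U^\dagger$, and through $\mathrm{SL}(U)$ otherwise.

Let $G_\tau$ be the simple factor acting on $U$. The projection of $\eta$ to $G_\tau^{\mathrm{ad}}$ is non-trivial, and $\eta$ is trivial on all components other than $U$ and $U^\dagger$. So $G_\tau$ acts trivially on those components. By Galois conjugation, $G^{\mathrm{der}}$ is $\IQ$-simple and $H_\IC$ has the stated decomposition.

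If $U=U^\dagger$, every component has equal Hodge numbers, which gives (S). Suppose that $U\neq U^\dagger$. The weights of $\eta$ on $U$ sum to $1$, so Lemma~\ref{lem:eta}(b) gives $\max h-\min h=1$. Duality gives $\max h+\min h=\dim U$. This gives (U).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slopes} and of Theorem~\ref{thm:ss}(a)]
Let $\lambda>0$ be the smallest slope of $M$, and apply Lemma~\ref{lem:aone}. A power of $F$ preserves each component, and all components in a cycle have the same slopes. So the slopes on $U_\tau$ are symmetric about $\frac12$ and lie in $[\lambda,1-\lambda]$. Write them as $\frac12\pm\epsilon_j$, with $\frac12-\lambda\ge\epsilon_1\ge\epsilon_2\ge\dots\ge0$. In case (U) there is one additional slope $\frac12$.

The sum of the positive slopes on $\operatorname{Lie}G_\tau$ is
\[\sum_{j=1}^m2(m+1-j)\epsilon_j\quad\text{in case (S)},\qquad\sum_{j=1}^k4(k+1-j)\epsilon_j\quad\text{in case (U)}.\]
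In both cases this is at most $(1-2\lambda)D_\tau$. So \eqref{eq:lower} gives
\begin{equation}\label{eq:lambda}
\dim V\ge1+\lambda D.
\end{equation}

In case (S), $D=g(m+1)/2$, and $\dim V\le3m$ by Theorem~\ref{thm:bound}(a). Hence $\lambda g<6m/(m+1)$.

In case (U), $D=fk(k+1)$, and $\dim V\le3k+1$ by Theorem~\ref{thm:bound}(b). Hence $\lambda f(k+1)\le3$.

In both cases $\lambda g<6$. This proves Theorem~\ref{thm:slopes}, and also Theorem~\ref{thm:ss}(a) for $g\ge12$.

Finally, let $g=11$ and $\lambda=\frac12$. Case (S) would require $m>11$, which is impossible. In case (U) we have $f=1$ and $k=5$. Then \eqref{eq:lambda} gives $\dim V\ge16$, whereas the second bound in Theorem~\ref{thm:bound}(b) gives $\dim V\le15$.
\end{proof}

\subsection{Supersingular Curves}

\begin{proof}[Proof of Theorem~\ref{thm:ss}(b) and (c)]
Suppose that the supersingular locus with $a$-number $a$ has dimension at least $e\ge1$ for infinitely many $p$. All $\delta_i$ vanish, so Proposition~\ref{prop:transfer} and Theorem~\ref{thm:bound}(a) give
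\begin{equation}\label{eq:both}
e+\tfrac12D\le\dim V\le3\sum_{i\in I(V)}c_i.
\end{equation}

We first bound the numbers $\rho_i$. On the rational cocharacters of a maximal torus containing $\eta$, consider the positive definite form $q(\cdot)=\sum_\chi\langle\chi,\cdot\rangle^2$, where $\chi$ runs over the weights of $H_\IC$. It is Weyl-invariant, so the centre and the simple factors are mutually orthogonal. Lemma~\ref{lem:eta}(a) gives $q(\eta)=2a$.

By Lemma~\ref{lem:eta}(c), each $G_i$ has a factor $G_\tau$ in which the component $\eta_\tau$ is non-zero. The long roots span the root space, so some long root $\alpha$ of $G_\tau$ satisfies $|\langle\alpha,\eta\rangle|\ge1$. By Cauchy--Schwarz,
\[1\le\langle\alpha,\eta_\tau\rangle^2\le\frac{4q(\eta_\tau)}{q(\alpha^\vee)}=\frac{2q(\eta_\tau)}{\rho_i}.\]
Summing over $i$, we obtain
\begin{equation}\label{eq:rho}
\sum_i\rho_i\le4a.
\end{equation}

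For each $i\in I(V)$, choose a constituent $U_i$ with $h^{0,1}(U_i)=c_i$ that lies in a single $G$-isotypic component $H_{\pi_i}$. If $U_i$ is balanced, then $3c_i\le\frac14D_i+27\rho_i$ by Lemma~\ref{lem:table}.

Suppose that $U_i$ is not balanced, and let $\mathfrak c$ be the cycle of $\pi_i$. Let $n$ be the common dimension of the components in $\mathfrak c$. The space $H_{\pi_i}$ is a sum of copies of $U_i$, so $|h(\pi_i)-n/2|>n/4$. Supersingularity forces the average of $h$ over $\mathfrak c$ to be $n/2$. Hence $n\le4a(\mathfrak c)$ by Lemma~\ref{lem:eta}(b).

Several indices $i$ may lead to the same cycle. The irreducible representations in that cycle are Galois conjugate, and each is a tensor product over the $G_i$. So $n\ge\prod\dim U_i\ge\sum c_i$, where the product and the sum are over those indices. The sum of the $c_i$ over all unbalanced $U_i$ is therefore at most $4a$.

Substituting in \eqref{eq:both} and using \eqref{eq:rho}, we find
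\begin{equation}\label{eq:final}
e+\tfrac14D\le27\cdot4a+3\cdot4a=120a.
\end{equation}
This proves (c).

For (b), let $2r$ be the dimension of the sum of all constituents for the $G_i$ with $i\in I(V)$. By Lemma~\ref{lem:table}, \eqref{eq:rho} and \eqref{eq:final},
\[r\le\sum_{i\in I(V)}\rho_iD_i\le4aD<1920a^2.\]
On the orthogonal complement of this sum, the monodromy acts through compact factors. So the Hodge bundle has a unitary flat summand of rank $g-r$. For a non-isotrivial one-parameter family of curves, such a summand has rank at most $(5g+1)/6$. This is \cite[Thm.~1.2.2]{CLZ}, which extends a bound of Xiao \cite{Xi}. Restricting to a curve in $V$, we get
\[g\le6r+1<11520a^2<(108a)^2.\]
Thus $a>\sqrt g/108$, which proves (b).
\end{proof}

\subsection{Prime Genus}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
The isocrystal $M[1/p]$ is the sum of two simple isocrystals of rank $g$, with slopes $\lambda=d/g$ and $1-\lambda$. A non-zero proper rational Hodge substructure of $H$ would give a non-zero proper sub-isocrystal with symmetric Newton polygon, and there is none. So the very general Jacobian over $V$ is simple.

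By the theorem of Tankeev and Ribet \cite{Ri}, the Hodge group of a simple complex abelian variety of odd prime dimension $g$ is one of the following: a torus, $\Sp_{2g}$, the restriction of scalars of $\mathrm{SL}_2$ from a totally real field of degree $g$, or a unitary group in $g$ variables over an imaginary quadratic field. In the last three cases it acts through its standard representation. A torus is excluded because $\dim V>0$.

In the two symplectic cases, each $U_\tau$ has the slopes $\lambda$ and $1-\lambda$ with equal multiplicity. The computation leading to \eqref{eq:lambda} applies and gives $\dim V\ge1+\lambda D$. For $\Sp_{2g}$ this reads
\[\dim V\ge1+d(g+1)/2>3g-3,\]
which is absurd. For the restriction of scalars of $\mathrm{SL}_2$ it reads $\dim V\ge1+d$, whereas $\dim V\le3$ by Theorem~\ref{thm:bound}(a).

In the unitary case $H_\IC=U\oplus U^\vee$. If Frobenius exchanged the two summands, every slope would have even multiplicity. But both slopes have the odd multiplicity $g$. So the summands are the two simple sub-isocrystals. Hence $\delta=0$ and the signature is $(r,s)=(g-d,d)$, with $r\ge6$ and $s\ge5$. Now \eqref{eq:lower} and Theorem~\ref{thm:bound}(b) give
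\[1+\tfrac12rs\le\max(3s,\;2s+r-2).\]
This is false. Indeed $\frac12rs\ge3s$, and $\frac12rs-(2s+r-2)=\frac12(r-4)(s-2)-2>0$.
\end{proof}

\end{document}
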